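\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\proof}{\noindent{\sc Proof.}\quad}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\zs}{\zeta_\star}
\begin{document}
\title{Finite-time rupture in the thin-film equation\\
for all mobility exponents slightly larger than two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study the no-flux problem for
\[
 u_t+(u^nu_{xxx})_x=0 \qquad\qquad(\star)
\]
in a bounded interval. Positive solutions are known to stay positive if $n\ge\frac{87}{38}$,
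and rupture is known to occur if $0<n<1$. Formal asymptotics have led to the expectation
that rupture is impossible when $n\ge2$.

We show that this expectation fails on a whole interval of exponents: there is $n_0>2$ such
that for every $n\in(2,n_0)$, some smooth positive solution of ($\star$) touches zero in
finite time. The singularity is asymptotically self-similar. Its profile passes many times
through a delayed Hopf bifurcation, and it is found by bringing two Cantor-like sets of
similarity exponents exponentially close to each other.\\[5pt]
{\bf Key words:} thin-film equation, rupture, self-similarity, delayed loss of stability\\
{\bf MSC (2020):} 35K65, 35B44 (primary); 35C06, 34E15, 76A20 (secondary)
\end{abstract}

\section{Introduction}
A viscous film which moves on a solid under surface tension is described, in the lubrication
approximation, by
\begin{equation}\label{0}
 \left\{\begin{array}{ll}
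 u_t+(u^nu_{xxx})_x=0, & x\in\Omega,\ t>0,\\[1mm]
 u_x=u_{xxx}=0, & x\in\partial\Omega,\ t>0,\\[1mm]
 u(x,0)=u_0(x), & x\in\Omega.
 \end{array}\right.
\end{equation}
Here $\Omega$ is a bounded interval. The values $n=3$, $n=2$ and $n=1$ correspond to no slip,
Navier slip and Hele-Shaw flow (\cite{ODB}). As there is no comparison principle, a basic
question is for which $n$ a positive film can {\em rupture}, that is, reach height zero in
finite time.

Entropy estimates exclude this for $n\ge4$ (\cite{BF}) and for $n\ge\frac72$
(\cite{BBDK}, \cite{BBD}, \cite{BP}). Hilder and Jansen recently lowered the bound to
$\frac{87}{38}$ by means of higher-order entropies (\cite{HJpos}). In the other direction,
touchdown can be forced through the boundary conditions (\cite{BBD}, \cite{CENV}), while for
the unforced problem (\ref{0}) it has been proved for $0<n<1$ (\cite{HJrup}). The formal and
numerical study of King and Bowen (\cite{KB}) finds touchdown scenarios up to $n=2$ and points
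to this value as the critical one. Positivity is accordingly expected in the remaining range
$n\ge2$ (see \cite[Sections 1.1.2 and 1.2]{HJpos}).

\medskip\noindent
{\bf Objectives and challenges.}\quad
We intend to produce rupture for {\em each} $n$ in an interval above $2$. If
\begin{equation}\label{prof}
 (U^nU''')'=\gamma U-yU',\qquad y\in\R,
\end{equation}
with $0<\gamma<\frac4n$, and if $b:=\frac1{4-n\gamma}$, then
\begin{equation}\label{ss}
 u_\star(x,t):=b^{1/n}(T-t)^{\gamma b}\,U\big(x/(T-t)^b\big)
\end{equation}
solves the equation in (\ref{0}). It describes rupture at one point if $U$ is positive and
grows like $|y|^\gamma$. This growth imposes two conditions, and for even $U$ there are two
parameters, $\gamma$ and $U''(0)$.

Equation (\ref{prof}) becomes tractable when $n$ and $\gamma$ are both close to $2$. In this
regime, however, the effect of $U''(0)$ on the far field is exponentially small. Since $n$ is
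prescribed, only one effective parameter remains. The main difficulty is to amplify the effect
of $U''(0)$ while keeping control of the behavior at infinity.

\medskip\noindent
{\bf Repeated slow passage.}\quad
For $n=\gamma=2$, all parabolas $\sqrt z\,y^2$ solve (\ref{prof}). For nearby parameters,
$z$ decreases slowly as $\ln y$ grows, and the parabolas lose stability at $z=\frac1{60}$. A
solution leaves them only after a delay. It then makes a fast excursion to a parabola with
larger $z$, and the process starts again. We shall see that the resulting return map expands
both forward and backward. The values of $\gamma$ for which the orbit starting from $y=0$
remains in the expanding region form a Cantor-like set, and so do those for which the orbit
arriving from $y=\infty$ does. Where the two sets are close enough, $U''(0)$ can close the gap.

The description of the delay through complex time is due to Neishtadt (\cite{N1}; see
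\cite{N2} for the role of a complex fold). Hopf points on lines of equilibria were studied in
\cite{FLA}. Our matching argument is modeled on the stable intersections of Cantor sets in
\cite{New} and \cite{MY} and on the blenders of \cite{BD}. The statements we need are proved below.

\medskip\noindent
{\bf Main results.}\quad
The construction gives the following profiles.

\begin{theo}\label{theo1}
There exists $n_0>2$ such that for each $n\in(2,n_0)$ one can find $\gamma\in(0,\frac4n)$ with
$4-n\gamma<1$ and an even positive solution $U\in C^\infty(\R)$ of (\ref{prof}) such that
\begin{equation}\label{far}
 \lim_{y\to\infty}y^{-\gamma}U(y)\in(0,\infty)
 \quad\mbox{and}\quad
 U^{(j)}(y)=O(y^{\gamma-j})\ \mbox{ as }y\to\infty\ \mbox{ for all }j\ge0 .
\end{equation}
\end{theo}

The solution (\ref{ss}) has only finitely many unstable directions in a suitable weighted space.
It can therefore be transferred to a bounded interval.

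\begin{theo}\label{theo2}
Let $n\in(2,n_0)$, and let $\Omega$ be a bounded open interval with midpoint $x_0$. Then there
exist $T>0$ and a positive $u_0\in C^\infty(\overline\Omega)$ for which (\ref{0}) has a smooth
positive solution in $\overline\Omega\times[0,T)$ such that, with $\gamma$ from Theorem
\ref{theo1},
\[
 \lim_{t\nearrow T}(T-t)^{-\gamma b}u(x_0,t)\in(0,\infty).
\]
As $t\nearrow T$, $u(\cdot,t)$ converges uniformly to a function which vanishes only at $x_0$
and is asymptotic there to a positive multiple of $|x-x_0|^\gamma$. The same holds for periodic
boundary conditions.
\end{theo}

Together with \cite{HJpos}, this places the threshold above which all positive films stay
positive in $(2,\frac{87}{38}]$. We do not settle the case $n=2$ itself, since Lemma
\ref{nodes} uses a freedom which is present only if $n\ne2$. We obtain no explicit value of
$n_0$, and we do not claim that these solutions are stable.

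\section{An autonomous form of the profile equation}
Even solutions of (\ref{prof}) correspond to solutions of
\begin{equation}\label{UM}
 U^nU'''=(\gamma+1)M-yU,\qquad M'=U,
\end{equation}
with $M(0)=U'(0)=0$. The one with $U(0)=1$ and $U''(0)=2a$ will be denoted by $U_a$. We put
\[
 k:=\frac4n,\qquad h:=2(k-\gamma),\qquad \beta:=\frac1h,\qquad \nu:=(2-k)\beta,
\]
and consider small $h$ and $\nu$. For $y>0$ let $s:=\ln y$, $D:=\frac{d}{ds}$, $U=y^kf$ and
$M=\frac{y^{k+1}m}{k+1}$. Then $f=m+\frac{Dm}{k+1}$, and (\ref{UM}) becomes
\[
 (D+k+1)(D+k)(D+k-1)(D-\nu h)m+f^{-n}(D+\tfrac h2)m=0.
\]
In terms of $z:=m^n$ and $X_j:=m^{-1}(D+\frac h2)^jDm$, this is a system for $z$ and
$X=(X_0,X_1,X_2)$:
\begin{equation}\label{sys}
\begin{gathered}
 Dz=nzX_0,\qquad DX_j=X_{j+1}-(\tfrac h2+X_0)X_j\quad(j=0,1,2),\\
 X_3=-\sum_{j=0}^2c_jX_j+\nu hk(k^2-1)-\frac1z\Big(1+\frac{X_0}{k+1}\Big)^{-n}(X_0+\tfrac h2),
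\end{gathered}
\end{equation}
with constants $(c_0,c_1,c_2)=(6,11,6)+O(h)$.

If $h=0$, all points $(z,0)$ are equilibria. Their nonzero eigenvalues are $-\mu_1,-\mu_2,-\mu_3$,
where
\begin{equation}\label{char}
 (\mu_j-1)(\mu_j-2)(\mu_j-3)=\frac1z .
\end{equation}
For $0<z<z_M:=\frac{3\sqrt3}2$ we write $\frac1z=\varrho^3-\varrho$ with $\varrho>\frac2{\sqrt3}$
and have
\begin{equation}\label{roots}
 \mu_3=2+\varrho,\qquad
 \mu:=\mu_2=\overline{\mu_1}=2-\tfrac\varrho2-i\sqrt{\tfrac34\varrho^2-1}.
\end{equation}
The equilibria with $z>\frac1{60}$ are normally attracting. Those with $z<\frac1{60}$ have a
two-dimensional unstable manifold. Throughout, $c$ and $C$ are positive constants which may
change from line to line.

\section{The limit problem I. Connecting orbits}
In this section and the next, $h=0$, that is, $n=\gamma=2$. With $g:=f-m$, $p:=Df$ and
$r:=Dp+2p$ we have
\begin{equation}\label{cyc}
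 Dr=-r-\frac g{f^2},\qquad Dp=r-2p,\qquad Dg=p-3g,\qquad Dm=3g .
\end{equation}
The function $G:=y^3g=yU-3M$ satisfies $G'=y^2p$, $G''=yr$ and $G'''=-g/f^2$. We also use
\begin{gather*}
 B:=UU''-\tfrac12U'^2,\qquad J:=\tfrac12U''-\frac1{6m},\\
 \E:=-U^{-3/2}G-2yU^{-1/2}+\tfrac32U^{-1/2}U'U''-\tfrac14U^{-3/2}U'^3 .
\end{gather*}
The last quantity is, up to a constant factor, the flux of the entropy $\int u^{3/2-n}$ of
\cite{BBDK} in similarity variables. Differentiation gives
\begin{equation}\label{lyap}
 B'=\frac{3M}U-y,\qquad \E'=\tfrac32U^{-5/2}B^2,\qquad DJ=\frac{g^2(f+m)}{2m^2f^2}.
\end{equation}
At the equilibrium $f\equiv\kappa$ we have $\E=\E_0(\kappa):=4\kappa^{3/2}-2\kappa^{-1/2}$.

We call a solution {\em oscillatory} if $(r,p,g)\notin\pm\mathcal C$, where
$\mathcal C:=\{r\ge0,\ p\le0,\ g\ge0\}$. Since $\mathcal C$ is backward invariant, this property
is preserved forward. As usual for cyclic feedback systems (\cite{MS}), (\ref{cyc}) shows that
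the zeros of $r,p,g$ are then simple and occur in this cyclic order. A {\em crest} is a local
maximum of $f$, and its {\em height} is the value of $f$. At a crest we have $g>0>r$, so that
\begin{equation}\label{crest}
 \E=\E_0(f)-gf^{-3/2}+3f^{1/2}r<\E_0(f).
\end{equation}
Let $\W$ be the set of nonconstant orbits which tend, as $s\to-\infty$, to an equilibrium with
$z=z_-<\frac1{60}$. They are oscillatory, because nonzero solutions in $\pm\mathcal C$ do not
decay backward.

\begin{lem}\label{basic}
Solutions with $U>0$ and $M>0$ extend to $y=\infty$ and remain positive. An oscillatory solution
which eventually satisfies $f\le1.1$ has crests at arbitrarily large $y$.
\end{lem}
\proof
We have $U'''\ge-y/U$, and $U'''\ge0$ unless $U>3M/y$. So $U'''$, $U''$ and $U'$ are bounded
below near a finite endpoint $y_1$, and $U$ has a limit in $[0,\infty]$ there. If it is zero,
then $U\le C(y_1-y)$ and $U'''\ge c(y_1-y)^{-2}$, whence $U'\to+\infty$, which is absurd.
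Otherwise $M\le CU$, so that $U'''$ is bounded and the solution extends.

If the second claim fails, then $r,p,g$ eventually have fixed signs. Since $G$ and $G'''$ have
opposite signs, $G''$ has the sign of $G$, and so has $G'$ by oscillation. We may take all three
positive. From $G'''\le-0.82\,G/y^3$ and convexity we get
$G''\ge0.41(G/y^2+G'/y)$, and hence $G\ge cy^{1.65}$. But $G''$ decreases, so that
$G\ge(\frac12-o(1))y^2G''$. This gives $G'''\le-0.4\,G''/y$ and thus $G\le Cy^{1.6}$, a
contradiction.
\qed

A sufficiently high crest traps the orbit.

\begin{lem}\label{trap}
On $\W$ we have $B\ge-y^2/4$. If an orbit in $\W$ has a crest of height $F$ with
$F^2\ge\frac5{12}$, then it converges to an equilibrium $f\equiv\kappa\in[0.64F,F]$.
\end{lem}
\proof
$B$ is positive at the minima of $f$. If $B(y_0)=0$ and $B<0$ on $(y_0,y)$, then $\sqrt U$ is
concave there, because $B=2U^{3/2}(\sqrt U)''$. Hence $3M\ge(y-y_0)U$ and $B'\ge-y_0$, so that
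$B\ge-y_0(y-y_0)\ge-y^2/4$.

Place the crest at $y=1$. Then $Fr=B\ge-\frac14$ gives $|r|\le0.6F$. The parabola
$P:=F(y^2-0.3(1-y)^2)$ is tangent to $U$ at $y=1$ and has $PP''-\frac12P'^2=-0.6F^2\le-\frac14$.
Thus $(\sqrt U-\sqrt P)''\ge0.3F^2(P^{-3/2}-U^{-3/2})$ for $y\le1$, and by comparison $U\ge P$
between the zero $y_1<0.354$ of $P$ and $1$. At the crest we therefore have
$m\ge3\int_{y_1}^1P=F(1-y_1^2)\ge0.8746F$.

Let $A_1,A_2,\dots$ be the integrals of $|p|\,ds$ over the successive intervals of constant sign
of $p$ after the crest. Integrating the first two equations in (\ref{cyc}), and using $f>m$
up to the first zero of $g$, we obtain
\[
 2A_1\le0.6F+\int\frac{Dm}{3m^2}\,ds\le0.6F+\frac1{3F}\Big(\frac1{0.8746}-1\Big)\le0.716F .
\]
Integrate now the equations for $g$, $r$ and $p$, in this order, between consecutive zeros.
The integral of $|g|$ is at most $A_j/3$. That of $|r|$ is at most $\sup f^{-2}$ times this
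amount, and $A_{j+1}$ is at most half of the latter. As long as $f\ge0.642F$ we have
$f^{-2}\le5.83$, so that $A_{j+1}\le\frac{5.83}6A_j$. Since the signs of $p$ alternate, $f$ stays
in $[0.642F,F]$ and converges. By (\ref{cyc}), $(r,p,g)\to0$.
\qed

The same reasoning applies to the solutions which are regular at the origin.

\begin{lem}\label{center}
For $a\in[0.8,1]$, $U_a$ is oscillatory and converges to an equilibrium with
$z=z(a)\in[0.64,2.25]$. The function $z(a)$ is analytic and not constant.
\end{lem}
\proof
Let $a\ge0.8$. For small $y$ the signs of $(r,p,g)$ are $(+,-,-)$. Until the first zero of $G$
we have $0<-G\le2y$ and $U\ge1+ay^2$, so that $\frac12U''$ increases by at most $\frac1{2a}$.
Since $D(\frac12U'')=-g/(2f^2)$, the last step of the previous proof shows that each further
monotone variation of $\frac12U''$ is at most $\frac1{6a^2}$ times the preceding one. So
$\frac12U''$, and with it $f$, converges to a limit in $[a,a+\frac1{2a}]$. Since this equilibrium
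is normally attracting, the limit is analytic in $a$. It is unbounded as $a\to\infty$.
\qed

Near an equilibrium with $z<z_M$, let $\xi$ be the coordinate of $X$ along the eigenvector
$(1,-\mu,\mu^2)$. The eigenvector for $\mu_3$ lies in the interior of $\pm\mathcal C$, so
$|X|\le C|\xi|$ for oscillatory solutions. Fix a small $\rho>0$. An orbit in $\W$ has a
{\em departure phase} $\theta$, defined modulo $2\pi$ by
$\xi\sim\rho e^{i\theta-\mu(z_-)(s-s_-)}$ as $s\to-\infty$ with some $s_-\in\R$. If it converges to
an equilibrium with $z=z_+\in(\frac1{60},z_M)$, it has an {\em arrival phase} $\phi$, defined in
the same way.

\begin{lem}\label{conv}
Each orbit in $\W$ converges to an equilibrium with $z=z_+(\theta,z_-)>\frac1{60}$. The function
$z_+$ is analytic. On $\{z_+<z_M\}$ the map $(\theta,z_-)\mapsto(\phi,z_+)$ is analytic, and its
Jacobian is nonzero almost everywhere.
\end{lem}
\proof
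By Lemma \ref{trap} we may assume that all crests are lower than $\sqrt{5/12}$. If there is a
last crest, then by Lemma \ref{basic} $f$ eventually increases beyond $1.1$, and eventually
$g>0$. Then $U''$ decreases, so $f$ is bounded and the orbit converges. If there is no last
crest, then $\E$ is bounded by (\ref{crest}). The states at the crests lie in a compact set,
since there $f>\sqrt{z_-}$, $0<g<f$ and $|r|\le\frac1{4f}$. By (\ref{lyap}), their limit points
have $B\equiv0$ and are equilibria, and there is only one of these because $\E_0$ is increasing.
So the orbit converges. Being oscillatory, it has $z_+\ge\frac1{60}$.

Near the equilibrium with $z=\frac1{60}$ define $\tilde z=z+O(|X|)$ by
$J=\tilde z^{1/2}-\frac16\tilde z^{-1/2}$. By (\ref{lyap}), $\tilde z$ increases, and
$\tilde z(s+1)-\tilde z(s)$ is comparable to $|\xi(s)|^2$. The terms quadratic in $X$ in the
equation for $\xi$ are nonresonant and can be removed. Hence
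\[
 \ln|\xi(s_2)|-\ln|\xi(s_1)|=-\int_{s_1}^{s_2}\re\mu(\tilde z)\,ds+O(1)
\]
while the orbit stays in a fixed small neighborhood. This excludes $z_+=\frac1{60}$. Moreover,
if $z_-=\frac1{60}-\delta$ with small $\delta$, then $\xi=O(\sqrt\delta)$ until
$\tilde z=\frac1{60}$, and by the last formula also afterwards. Once
$\tilde z\ge\frac1{60}+\sqrt\delta$, $\xi$ decays at a rate of at least $c\sqrt\delta$. Therefore
\begin{equation}\label{hopf}
 z_+\le\tfrac1{60}+C\sqrt\delta .
\end{equation}
Analyticity follows from that of the stable and unstable fibers of a line of equilibria.

Since $(p,g)$ never vanishes, $\phi$ winds once when $\theta$ does, provided that $z_+<z_M$ on the
whole circle. By (\ref{hopf}), two circles with suitable $z_-$ near $\frac1{60}$ have images with
disjoint ranges of $z_+$. The image of the annulus between them then contains an open set, so
the Jacobian is not identically zero. Finally, the Jacobian vanishes precisely when the tangent
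space of $\W$ contains the direction which decays like $e^{-\mu_3s}$. As $\mu_3$ is simple and has
the largest real part for all $z>0$, this is an analytic condition on the whole connected
cylinder of pairs $(\theta,z_-)$.
\qed

\section{The limit problem II. A large excursion}
In this section we fix $z_-=\kappa^2\in(\frac1{1394},\frac1{1320})$ and show that some orbit has
$z_+>\frac12$. By (\ref{lyap}) it is enough to make $\E$ positive.

To {\em normalize} at a point where $f=F$ means to move this point to $y=1$, to divide $f,m,g$ by
$F$, and to write $y=e^{\eps s}$ with $\eps:=F^{2/3}$. In this section a prime denotes the
derivative with respect to this new $s$, and $p:=f'$, $q:=f''$, $\lambda:=g/f$. Then
\begin{equation}\label{norm}
 m'=3\eps g,\qquad g'=p-3\eps g,\qquad q'+3\eps q+2\eps^2p=-g/f^2 .
\end{equation}
With $U=y^2f$, $G=y^3g$, $S:=(y-1)/\eps$ and $Y:=(1-y^{-1})/\eps$ we have $dG=y^3df$ and
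\begin{gather}
 G_S=y^2p,\quad G_{SS}=y(q+2\eps p),\quad G_{SSS}=-\lambda/f=-yG/U^2,\label{GS}\\
 f_Y=yp,\quad f_{YY}=y^2(q+\eps p),\quad f_{YYY}=-G/f^2 .\label{fY}
\end{gather}
The quantity $\Nc:=G_S^2-2GG_{SS}$ satisfies $\Nc_S=2yG^2/U^2$. A {\em hump} is a maximal interval
on which $g>0$. After normalizing at a crest, we write $g_0:=g(0)>0$ and $q_0:=-q(0)>0$.

\begin{lem}\label{lam}
If a crest has $\eps\le0.145$ and $g_0\le0.28$, then $\lambda<0.4$ on its hump.
\end{lem}
\proof
Since $\lambda'=(1-\lambda)p/f-3\eps\lambda$, $\lambda$ decreases after the crest. Before it,
$f\cdot(p/f)''=q'-p^3/f^2<0$ at each zero of $(p/f)'$. So $\lambda$ has no local minimum after its
maximum, which we place at $S=-d$. Thus $G_{SSS}\le-g_0$ on $[-d,0]$.

Suppose that $\lambda\ge0.4$ at $S=-d$. There $\lambda'=0$ gives $G_S\ge5\eps G/y$, and
$y^3f\ge y^3-(g_0-G)$ gives $G\ge\frac23(y^3-g_0)$. By concavity of $G_S$ we also have
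$g_0-G\ge\frac d2G_S+\frac1{12}g_0d^3$. Since $\eps d=1-y$, these inequalities imply
\[
 1\ge\Big(\frac{y^3}{0.28}-1\Big)_+\Big(\frac5{3y}-1\Big)+27.3\,(1-y)^3 .
\]
This is false for all $y\in(0,1]$. One of the summands exceeds $1$ if $y\le\frac23$ or $y\ge0.9$.
In between, the sum is convex with a minimum larger than $1.03$ near $y=0.73$.
\qed

We can now select a crest of definite amplitude. The point is that the level $m$ cannot drift
far while the oscillation is small.

\begin{lem}\label{good}
Some orbit has a crest with $\eps\le0.145$, $0.15\le g_0\le0.28$ and $g_0q_0\ge0.0728$.
\end{lem}
\proof
Crests are transversal zeros of $p$. Starting near the equilibrium, we follow one crest
continuously as the phase runs through $\R$, oriented so that each full turn leads to the next
crest of the same orbit. By Lemma \ref{basic} this is possible as long as its height $F$ stays
below $1.1$. Stop when $F=2\kappa$ or $g_0=0.28$ for the first time. This happens because
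$z_+>\frac1{60}>4\kappa^2$. All earlier crests of the resulting orbit obey the same bounds. So,
after normalization, $f\le1$ and $\lambda<0.4$ for $s\le0$. By (\ref{crest}), $F>\kappa$, and hence
$0.089<\eps<0.145$.

{\em Case $g_0=0.28$.} On the hump and before the crest, $G\ge g_0(1-v^2)$, where $v:=|S|/d$ and
$d:=\sqrt{2g_0/q_0}$. Also $f\le1-g_0+G$. Integrating $\Nc_S=2y^{-3}G^2/f^2$ from the beginning of
the hump, we find
\[
 g_0q_0\ge g_0^2d\int_0^1(1-v^2)^2(1+3\eps dv+2g_0v^2)\,dv
 =g_0^2d\Big(\frac8{15}+\frac{\eps d}2+\frac{16g_0}{105}\Big).
\]
If $q_0<0.26$, then $d>1.467$ and this gives $q_0>0.263$. So $q_0\ge0.26$, as required.

{\em Case $F=2\kappa$.} Now $\eps>0.142$. With integrals over $(-\infty,0)$, let
\[
 I_j:=\int(g^{(j)})^2,\qquad K:=\int\lambda^2,\qquad K_1:=\int\frac{\lambda^3}{1-\lambda},
 \qquad \Pi:=\int p^2 .
\]
Then $I_0\le K$ and $K_1\le\frac23K$. We multiply
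$g'''+6\eps g''+11\eps^2g'+6\eps^3g=-g/f^2$ by $g$ and by $g'$. Using
$(-\ln(1-\lambda)-\lambda)'=gg'/f^2-3\eps\lambda^3/(1-\lambda)$, we obtain
\begin{align*}
 K&=g_0q_0+8\eps^2g_0^2+6\eps I_1-6\eps^3I_0,\\
 I_2&=3\eps g_0q_0+3\eps^3g_0^2-\ln(1-g_0)-g_0+11\eps^2I_1+3\eps K_1 .
\end{align*}
Moreover, $2I_1+6\eps g_0^2=-2\int gg''\le K+I_2$ and $-\ln(1-g_0)\le g_0+0.62g_0^2$. Inserting the
two identities gives $0.6464\,I_1\le1.725\,g_0q_0$. Consequently
\[
 K\le3.33g_0q_0+0.17g_0^2,\qquad
 \Pi=I_1+3\eps g_0^2+9\eps^2I_0\le3.31g_0q_0+0.47g_0^2 .
\]
Next, $e:=fq+\eps fp-\frac12p^2$ satisfies $e'+2\eps e=-\lambda$, so that
$\int\lambda=q_0+3\eps\Pi-\frac34\eps^2$. Therefore
\[
 \ln(2(1-g_0))=3\eps\int\frac gm=3\eps\Big(\int\lambda+K+K_1\Big)
 \le0.435\,(q_0+7g_0q_0+0.5g_0^2-0.015),
\]
which yields $q_0(1+7g_0)\ge1.6-2.85g_0$. For $g_0\in[0.15,0.28]$ this implies
$g_0q_0\ge0.0728$.

If $g_0<0.15$, it implies $q_0>0.57$. On the part of the hump in $-1\le S\le0$ we would have
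$f\ge1-g_0/y^3\ge0.76$ and $|G_{SSS}|\le0.53$, hence $G_{SS}<0$. As $G_{SS}>0$ at the beginning of a
hump, the hump would contain $S=-1$. But $G(-1)\le0.15-0.285+0.089<0$.
\qed

Such a crest is followed by a deep dip.

\begin{lem}\label{dip}
On the interval with $g<0$ that follows this crest, $U$ has a critical point at which
$m\ge1.9f$ and $U_{SS}\ge0$. If we normalize there, then $\eps\le0.08$, and $\Nc\ge4\eps^2$ at the
beginning of the interval.
\end{lem}
\proof
{\em From the crest to the end $S=d$ of the hump.} Here $q_0\ge0.26$,
$d\le\sqrt{2g_0/q_0}<1.5$ and $U\le y^2-\frac12q_0S^2$. The resulting bound for $U^2/y$ is largest
for $\eps=0.145$, in which case $U\le1.11+0.075S$. It follows that $y/U^2\ge0.8$. Since
$G_{SSS}\le0$, we have $G\ge g_0(1-S^2/d^2)$, and so $-G_{SSS}\ge0.8g_0(1-S^2/d^2)$. Taylor's formula
now gives
\[
 g_0\ge\tfrac12q_0d^2+0.12g_0d^3,\quad
 |G_S(d)|\ge\frac{g_0}d\big(2+\tfrac7{75}d^3\big),\quad
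 |G_{SS}(d)|\ge\frac{g_0}{d^2}\big(2+\tfrac{22}{75}d^3\big).
\]
The first inequality implies $g_0\ge0.1907\,d\,(1-0.12d^3)^{-1/2}$ and $d\le1.275$. We use
(\ref{GS}) and $|G_S|\le d\,|G_{SS}|$ to conclude that at $S=d$,
\[
 -p\ge\frac{0.3814(1+0.106d^3)}{(1+0.145d)^2}\ge0.32,\qquad
 -(q+\eps p)\ge\frac{0.3814(1+\frac{11}{75}d^3)}{d\sqrt{1-0.12d^3}\,(1+0.145d)^2}\ge0.32 .
\]
The first quotient is smallest near $d=0.93$, and the second is decreasing. At the same point,
$f=1-\int y^{-3}|dG|\in[0.72,0.9]$, because $y\le1+0.77g_0$.

{\em The descent.} Normalize at the end of the hump, so that now $\eps\le0.136$. Regard
$V:=\frac12f_Y^2$ as a function of $\sigma:=1-f$. By (\ref{fY}),
\[
 V_{\sigma\sigma}=-\frac{\int_0^\sigma y^3\,d\sigma}{(1-\sigma)^2\sqrt{2V}},\qquad
 y=\frac1{1-\eps Y},\qquad Y=\int_0^\sigma\frac{d\sigma}{\sqrt{2V}} .
\]
With some $l\in[0.72,0.9]$, the first step gives
\[
 V(0)+V_\sigma(0)\sigma\ge0.0512\,l^{-2/3}+0.32\,l^{1/3}\sigma>0.0547+0.3\sigma
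 \qquad\mbox{on }[0,0.55].
\]
Define $\underline V$ by $\underline V(0)=0.0547$, $\underline V_\sigma(0)=0.3$ and
$\underline V_{\sigma\sigma}=-\omega_i\sigma(1-\sigma)^{-2}$ on $(\sigma_{i-1},\sigma_i)$, with the values
\[
\begin{array}{c|ccccccc}
 \sigma_i&0&0.1&0.2&0.3&0.4&0.5&0.55\\ \hline
 \omega_i& &3.4&2.9&2.7&2.6&3.2&4.5\\
 v_i&0.330&0.410&0.467&0.500&0.500&0.429&0.314\\
 Y_i&0&0.271&0.499&0.706&0.906&1.121&1.256\\
 t_i&1&1.120&1.235&1.354&1.484&1.643&1.755
\end{array}
\]
A second primitive of $\sigma(1-\sigma)^{-2}$ is $(\sigma-2)\ln(1-\sigma)-2\sigma$, and evaluating it shows
$(2\underline V(\sigma_i))^{1/2}\ge v_i$. As long as $V\ge\underline V$, concavity shows that $Y$ increases
by at most $2(\sigma_i-\sigma_{i-1})/(v_{i-1}+v_i)$ on the $i$-th interval. So $Y\le Y_i$ and $y^3\le t_i$
there. The mean of the step function $(t_j)$ over $(0,\sigma_i)$ is less than
$\omega_i\min\{v_{i-1},v_i\}$ for each $i$. Hence $V_{\sigma\sigma}\ge\underline V_{\sigma\sigma}$, and $V>\underline V$
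persists up to $\sigma=0.55$.

Let $Y_e$ and $y_e$ be the values at $\sigma=0.55$, so that $\eps y_e\le0.165$. The same piecewise
linear lower bound for $V$ shows that the mean of $Y_e-Y$, which equals
$\frac1{0.55}\int_0^{0.55}\sigma(2V)^{-1/2}d\sigma$, is at most $0.62$. By Jensen's inequality,
\[
 \frac mf=1+\frac1{0.45}\int_0^{0.55}\big(1+\eps y_e(Y_e-Y)\big)^{-3}d\sigma>1.91
 \qquad\mbox{at }\sigma=0.55 .
\]
At this point $U<1$ and $U_S=y(p+2\eps f)<0$. Up to the next critical point of $U$, $G$ decreases,
and $m/f=3M/(yU)$ increases whenever it is below $3$. At that point $f<0.45$, so the new value of
$\eps$ is at most $0.136\cdot0.45^{2/3}<0.08$. The claim on $\Nc$ says that $|G_y|$ at the end of the
hump is at least twice the value of $U$ at the critical point. This is invariant under
normalization, and it holds since $0.33/0.136>2$.
\qed

The rebound from this dip dissipates enough entropy.

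\begin{lem}\label{big}
The above orbit has $z_+>\frac12$.
\end{lem}
\proof
Normalize at the critical point, and put $\Lambda:=m(0)\ge1.9$, $B_0:=U_{SS}(0)$ and $H:=-G$. Then
\[
 U^2U_{SSS}=H=\Lambda-U+\eps\Big(3\int_0^SU-SU\Big),\qquad H_S=2\eps U-yU_S .
\]
Suppose that $B_0<\frac12$. At $S=-v\in[-1,0]$ we then have $U\le1+\frac14v^2$ and
$H\ge\Lambda-1-0.16v-\frac14v^2$, so that $H/U\ge(\Lambda-1)(1-0.3v-0.3v^2)$. Since
$\Nc(0)=4\eps^2+2(\Lambda-1)B_0$, integration of $\Nc_S$ gives
\[
 B_0\ge0.9\int_0^1(1-0.08v)(1-0.3v-0.3v^2)^2dv>0.51 .
\]
So in fact $B_0\ge\frac12$.

For $S>0$, and until $U=1.9$, we have $H\ge1.9-U$. The normalized $B=UU_{SS}-\frac12U_S^2$
increases there, because $B_S=H/U$. Write $U=\cos^{-2}\vartheta$. From $(U_S^2/U)_S=2BU_S/U^2$ we get
$U_S\le\sqrt{2B}\tan\vartheta$, that is, $dS\ge\sqrt{2/B}\cos^{-2}\vartheta\,d\vartheta$. Hence
$B^{3/2}\ge2^{-3/2}+\frac3{\sqrt2}(1.9\vartheta-\tan\vartheta)$. With $\cos^2\vartheta_1=\frac1{1.9}$ it follows that
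\[
 \frac32\int B^2U^{-5/2}dS
 \ge\int_0^{\vartheta_1}\Big(\frac34+\frac92(1.9\vartheta-\tan\vartheta)\Big)\cos^3\vartheta\,d\vartheta
 \ge\frac34\cdot0.579+\frac92\cdot0.151>1.1 .
\]
By (\ref{lyap}), $\E$ is a positive multiple of $\Lambda-3+\frac32\int_0^SB^2U^{-5/2}dS$. It therefore becomes
positive, and $\E_0(\sqrt{z_+})>0$.
\qed

\begin{cor}\label{range}
For each $z_-\in(\frac1{1394},\frac1{1320})$, the range of $z_+(\cdot,z_-)$ contains $[\frac5{12},\frac12]$.
\end{cor}
\proof
The height of the crest followed in the proof of Lemma \ref{good} must reach $\sqrt{5/12}$, for
otherwise $f^2\le\frac5{12}$ on all orbits, contrary to Lemma \ref{big}. Lemma \ref{trap} then gives an orbit
with $z_+\le\frac5{12}$, and $z_+$ is continuous.
\qed

\section{Exponentially small splitting of two slow solutions}
We return to $h\ne0$. Solutions with $X=O(h)$ have $X\approx-\frac h2\chi\cdot(1,0,0)$, where
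$\chi(z):=\frac{1-12\nu z}{1+6z}$. We shall compare such a solution coming from large $z$ with one
which goes to $z=0$. Put
\[
 \zs:=-1-\ln6+i\pi,\qquad \zeta(z):=\zs+\int_{-1/6}^z\frac{dz}{z\chi},\qquad
 I(z):=\int_{-1/6}^z\mu_2\,d\zeta,
\]
with paths in the upper half-plane. For $\nu=0$, $\zeta=\ln z+6z$ maps this half-plane onto itself with
the ray $\zs+(-\infty,0]$ removed. With $\delta:=z+\frac16$ we have
\begin{equation}\label{local}
 \zeta-\zs\sim-\frac{18}{1+2\nu}\delta^2,\qquad \mu_2\sim-\frac{36}{11}\delta
 \qquad\mbox{as }\delta\to0 .
\end{equation}
Write $X=-\frac h2\chi\cdot((1,0,0)+W)$ and $W=\sum_jw_j(1,-\mu_j,\mu_j^2)$. Then
$D\zeta=-\frac{nh}2(1+W_0)$, and substitution in (\ref{sys}) gives
\begin{equation}\label{w}
 h\frac{dw_j}{d\zeta}=\frac{\mu_jw_j}{1+w_1+w_2+w_3}+r_j(\zeta,w),\qquad j=1,2,3 .
\end{equation}
On the domains used below, $r_j$ is holomorphic for $|w|\le c$, with
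\begin{equation}\label{rj}
 |r_j|\le C|h||\delta|^{-2}\ \mbox{ if }|z|\ge c,\qquad
 |r_j|\le C|h||\mu_j|(|z|+|w|)\ \mbox{ if }|z|\le c .
\end{equation}
The first bound comes from the derivative of $\ln\chi$. For the second, note that
$|\mu_j|\sim|z|^{-1/3}$. The errors in the first two equations for $W$ are $O(h(|z|+|w|))$ times the
respective component of $(1,0,0)+W$. The third has the additional error $O(h+hw/z)$, and it
enters (\ref{w}) with a factor $O(|\mu_j|^{-2})$.

In this section $n$ is fixed and $\beta$ may be complex, with $|\beta-\beta_0|\le\sqrt{\beta_0}$ for a large real
$\beta_0$. Following the usual practice (\cite{W}), we call a path {\em $j$-descending} if
$\re(\mu_j\,d\zeta)\le-c|\mu_j||d\zeta|$ along it. It suffices to check this for $\nu=0$ and real $h$. Let $\ell$
be the segment from $\zs$ to $\zeta_0:=\re\zs+\pi/\sqrt3$, where $z=z_0\approx0.15$.

\begin{lem}\label{args}
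Let $\nu=0$ and $\im z\ge0$.\\
i) We have $0\le\arg\mu_1\le\frac{2\pi}3$, $\im\mu_2\le0$ and $-\frac13\arg z\le\arg\mu_3\le0$.\\
ii) If $|z|>\frac16$, then $\re\mu_j>0$ for all $j$.\\
iii) On $\ell$, and to the left of it below $\im\zeta=\pi$, we have $|z|\le\frac16$ and
$-\pi\le\arg\mu_2\le-\frac\pi4$.\\
iv) On $\ell$ we have $\arg\mu_3>-\frac\pi6$.
\end{lem}
\proof
Taking imaginary parts in (\ref{char}) shows that $\mu_1$ lies in the upper half-plane between the
branches of the hyperbola $3(\re\mu-2)^2-(\im\mu)^2=1$. The roots $\mu_2$ and $\mu_3$ lie in the lower
half-plane, to the left and to the right of it. Taking arguments in (\ref{char}) completes i). If
$\re\mu_j\le0$, then $|1/z|\ge6$, which is ii).

The arc $|z|=\frac16$ is mapped to a cycloid from $\zs$ to $\re\zs+2>\zeta_0$, and it lies to the right of
$\ell$ by convexity. If $\arg\mu_2>-\frac\pi4$, then $R:=\re\mu_2\in(0,1.43)$ and
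$|z|^{-2}\le\prod_{j=1}^3((j-R)^2+R^2)<36$. This proves iii).

If $\arg\mu_3\le-\frac\pi6$, then $\re\mu_3\ge3.218$ and $|\im\mu_3|\ge1.858$, so $z=\frac R6e^{i\vartheta}$ with
$R\le\frac12$. On $\ell$ we have $\sqrt3(1+\ln R)+\vartheta-\pi+2R\sin(\vartheta+\frac\pi3)=0$. The left-hand side
is nondecreasing in $\vartheta$ and negative at $\vartheta=\pi$, a contradiction.
\qed

For a large constant $R$ put $d_0:=R\beta_0^{-2/3}$. Let $\Omega^+$ be the part of the strip $|\im\zeta|\le\pi-d_0$ on and
to the left of $\ell\cup\overline\ell$, and let $\Omega^-:=\{\re\zs+d_0\le\re\zeta\le0,\ |\im\zeta|\le4\}$. The roots are
continued across the real axis, so that $\mu_1(\zeta)=\overline{\mu_2(\overline\zeta)}$ for real $\nu$.

\begin{lem}\label{slow}
There are solutions $w^\pm$ of (\ref{w}) on $\Omega^\pm$, holomorphic in $(\zeta,\beta)$, such that
\begin{equation}\label{wb}
 |w_j^\pm|\le\frac{C|h||z|}{|\delta|^2\min\{1,|\mu_j|\}}\qquad\mbox{and}\qquad w_3^+(\zeta_0)=w_3^-(\zeta_0).
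\end{equation}
For real $\beta$ they give real orbits of (\ref{sys}), and $w^+$ satisfies (\ref{far}). The solution $w^-$
extends, with $w^-=O(h)$, to a neighborhood of the real interval $z_0\le z\le2.4$.

Moreover, for fixed $\zeta_1<\zeta_0$, $w^+$ belongs to a family of solutions satisfying (\ref{far}) which is
parametrized by $w_3(\zeta_1)$ in a disc of radius $c|h|$. In this family, $w_1(\zeta_1)$ and $w_2(\zeta_1)$ are
holomorphic and uniformly Lipschitz functions of $w_3(\zeta_1)$.
\end{lem}
\proof
Write (\ref{w}) as $hw_j'=\mu_jw_j+F_j$ and use variation of constants along a $j$-descending path.
The kernel is at most $\exp(-c\int|\mu_j||d\zeta|/|h|)$. The logarithmic derivative of the weight in
(\ref{wb}) is $O(|\delta|^{-2})$, and $|h||\delta|^{-3}\le CR^{-3/2}$. So for large $R$, the map from $F_j/\mu_j$ to
$w_j$ is bounded in the weighted supremum norm. By (\ref{rj}), the integral equations preserve a
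bound of the form (\ref{wb}) and are contractive. It remains to specify the paths. Their properties
follow from Lemma \ref{args} and (\ref{local}).

In $\Omega^+$, the paths for $w_2$ run from $-\infty$ along the upper edge, then parallel to $\ell$, and
vertically downward once they have reached the real axis. Those for $w_1$ are their mirror images.
Those for $w_3$ run from $\zeta_0$, where a value of order $h$ is prescribed, along $\ell$ or $\overline\ell$ and then
horizontally to the left. The fixed point has $w=O(hz)$ as $z\to0$. Hence $D\ln m=-\frac h2+O(z)$, where
$z$ decays exponentially in $s$. Together with Cauchy's estimates this gives (\ref{far}). The last
assertion follows from the same construction in $\Omega^++\zeta_1-\zeta_0$.

We define $w^-$ by $W=0$ at a fixed large real $\zeta$, where the $\mu_j$ are close to $1,2,3$. From there we
move diagonally to any height in $[-5,5]$ and then to the left. While $|z|>\frac16$, these paths descend for
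all three roots. The matrix of the linear part of the equation for $W$ is thus uniformly stable,
and a quadratic Lyapunov function gives $W=O(h)$. This covers the upper, lower and right edges of
$\Omega^-$. Inside $\Omega^-$ we integrate $w_1$ upward, $w_2$ downward and $w_3$ leftward. This reproduces
(\ref{wb}) on each subrectangle $\{\re\zeta\ge\mbox{const}\}$, and continuation to the left gives $w^-$ on all
of $\Omega^-$.
\qed

The two solutions differ by an amount of order one near $\zs$, and this determines their distance
on the real axis.

\begin{lem}\label{split}
For real $\beta\to\infty$, uniformly for small $\nu$,
\[
 (w_2^+-w_2^-)(\zeta_0)=e^{\beta I(z_0)+\Theta(\beta)},\qquad \Theta=O(\ln\beta),\qquad
 \Theta^{(j)}=o(1)\ \mbox{ for }j\ge1 .
\]
\end{lem}
\proof
Put $\delta=(11(1+2\nu)h/1296)^{1/3}x$. For bounded $x$, (\ref{wb}) gives $w_1^\pm,w_3^\pm\to0$, and
subsequences of $V^\pm:=(1+w_2^\pm)/x$ converge. In this scaling (\ref{sys}) reduces to
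\[
 11\chi^{-1}D\big(\chi(1+W_0)\big)=36\delta W_0+O(h^{2/3}).
\]
So the limits solve $VV_x=xV-1$, with $xV=1+O(x^{-3})$. The variable $\tau:=\frac12x^2-V$ satisfies
$dx/d\tau=\frac12x^2-\tau$. Thus $x=-2A'/A\sim\sqrt{2\tau}$, where $A''=\frac12\tau A$. The domain of $V^+$ contains
the far part of the ray $\arg\tau=\frac\pi6$, and that of $V^-$ the far part of $\arg\tau=\frac{4\pi}3$. The
respective $A$ decays along this ray. Up to constants, therefore,
\[
 A^+=\operatorname{Ai}(2^{-1/3}\tau),\qquad A^-=\operatorname{Ai}(2^{-1/3}e^{-4\pi i/3}\tau).
\]
The limits are thus unique, and they differ everywhere since $A^+$ and $A^-$ are independent. So
with $E:=w^+-w^-$ and $\zeta_t:=\zs+4d_0e^{-i\pi/3}$, the value $E_2(\zeta_t)$ has a nonzero limit.

Along $\ell$, (\ref{w})--(\ref{wb}) show that $E$ solves a linear system
\[
 hE_2'=\mu_2E_2+O(h\delta^{-2})E,\qquad hE_j'=\mu_jE_j+O(h\delta^{-3})E\quad(j=1,3).
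\]
Let $(T_1,T_2,T_3)(\zeta)$ be the solution of the adjoint system with value $(0,1,0)$ at $\zeta_t$. Going up
$\ell$, $\mu_1$ and $\mu_3$ descend while $\mu_2$ ascends. Hence the cone
$|T_1|,|T_3|\le C|h||\delta|^{-2}|T_2|$ is invariant going down. Since $\int_\ell|\delta|^{-2}|d\zeta|=O(\ln\beta_0)$ below
$\zeta_t$, and $\beta I=O(1)$ at $\zeta_t$, we obtain
\[
 \ln T_2(\zeta_0)=-\beta I(z_0)+O(\ln\beta_0)\qquad\mbox{for }|\beta-\beta_0|\le\sqrt{\beta_0}.
\]
By Cauchy's estimates, the derivatives of this error are $o(1)$ for $|\beta-\beta_0|\le1$. As $E_3(\zeta_0)=0$,
\[
 E_2(\zeta_t)=T_2(\zeta_0)\big(E_2(\zeta_0)+O(h)E_1(\zeta_0)\big).
\]
The mirror relation holds along $\overline\ell$, with a factor of comparable modulus if $|\beta-\beta_0|\le1$. Solving
both gives $T_2(\zeta_0)E_2(\zeta_0)=E_2(\zeta_t)+O(h)$ on this disc, and Cauchy's estimates finish the proof.
\qed

The zeros of $\re I$ are the points at which this difference becomes visible.

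\begin{lem}\label{action}
For small $\nu$, $\re I$ has exactly two zeros in $(0,z_M)$, namely
$z_d\in(\frac1{1394},\frac1{1320})$ and $z_b\in(\frac5{12},\frac12)$. It is negative between them, and
$\re I(2.25)<17.5$. The functions $z_b$, $B_1:=\im I(z_d)$ and $B_2:=\im I(z_b)$ are analytic in $\nu$, with
$z_b'(0)\ne0$. The functions $b_j:=\frac d{d\nu}(\nu B_j)$ do not vanish, and $b_2/b_1$ is not constant.
\end{lem}
\proof
$\re I$ decreases for $z<\frac1{60}$ and increases afterwards. For $\nu=0$, integration with respect to $\mu$ gives
\begin{align*}
 I&=\mu(6z-3)-4\ln(1-\mu)+4\ln(1-\tfrac\mu2)-6\ln(1-\tfrac\mu3),\\
 \re I&=(2-\tfrac\varrho2)(6z-3)-5\ln\varrho-\ln(\varrho+1)+\ln\tfrac{729}{16},\\
 \tfrac1{12}\partial_\nu I&=\mu(z+3z^2)-\tfrac{11}4\ln(1-\mu)+\ln(1-\tfrac\mu2)+\tfrac74\ln(1-\tfrac\mu3)
 +\frac{3/4}{\mu-1}+\frac3{\mu-2}+\frac{3/4}{\mu-3}+\frac52 .
\end{align*}
At $\varrho=1.174$, $1.55$, $1.585$, $11$, $11.2$, the values of $\re I$ round to $17.09$, $0.40$, $-0.03$, $-0.17$,
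$0.02$. This proves the first claims. The zeros are at $\varrho\approx11.177$ and $\varrho\approx1.5823$, where
\[
 B_1\approx22.7,\quad\partial_\nu I\approx-1.44-0.13i,\qquad\mbox{and}\qquad
 B_2\approx-6.13,\quad\partial_\nu I\approx10.1-15.6i .
\]
So $z_b'(0)\ne0$. From $B_j'=\im\partial_\nu I-\frac{\im\mu}{\re\mu}\re\partial_\nu I$ we get
$B_1'/B_1<0.2$ and $B_2'/B_2>1.2$ at $\nu=0$, where $b_j'/b_j=2B_j'/B_j$.
\qed

\section{The return map}
From now on we fix a small $\nu_\star>0$, to be chosen in Lemma \ref{nodes}. We let $n\searrow2$ and keep the
real number $\beta$ within a bounded distance of $\nu_\star/(2-k)$. Thus $\beta\to\infty$ and $\nu\to\nu_\star$. Derivatives
with respect to $\beta$ are taken at fixed $n$.

By Lemma \ref{center} we can fix a small interval $\mathcal A\subset[0.8,1]$ on which $z'(a)\ne0$. We call small
neighborhoods of the equilibria with $z=z_b$ or $z\in z(\mathcal A)$ {\em entry zones}, and a small
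neighborhood of the one with $z=z_d$ the {\em exit zone}. Let $X^\pm(z)$ correspond to $w^\pm$, and fix $\zeta_1$
slightly below $\zeta_0$. We use $Z:=X-X^-(z)$ for $\zeta\ge\zeta_1$ and $Z:=X-X^+(z)$ for $\zeta\le\zeta_1$.

\begin{lem}\label{nf}
For each $N$ there are coordinates $(\hat\zeta,\xi,\xi_3)$, depending smoothly on $(z,Z,h,\nu)$, such that
\[
 D\hat\zeta=-h\,\hat a(\hat\zeta,h),\qquad D\xi=-\hat\mu(\hat\zeta,h)\,\xi,\qquad
 D\xi_3=-\hat\mu_3(\hat\zeta,h)\,\xi_3,
\]
where $(\hat a,\hat\mu,\hat\mu_3)=(1,\mu,\mu_3)+O(h)$, up to the following smooth remainders: $O(h^N)$ in the
first equation and $O(h^N|Z|)$ in the others; $O(|Z|^2)$ outside the zones, and also in the third
equation in the entry zones; $O(|Z||\xi_3|)$ in the exit zone. On $\{Z=0\}$ we have $\hat\zeta=\zeta$.
\end{lem}
\proof
Repeated use of (\ref{w}) and of Cauchy's estimates shows that $X^+$ and $X^-$ have the same
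asymptotic series in $h$, together with their derivatives. The set $\{Z=0\}$ is invariant, and we
remove terms order by order in $h$. Those linear in $Z$, except for the diagonal ones, are removed
algebraically, as the $\mu_j$ are distinct and nonzero.

In an entry zone, a term $F=O(|Z|^2)$ in the first or second equation is removed by adding
$\int_0^\infty F\,ds$ or $\int_0^\infty e^{\mu s}F\,ds$ to the variable. The integrals are taken along the flow for $h=0$,
and they converge with all derivatives. In the exit zone we first straighten the manifold $\W$ to
$\{\xi_3=0\}$. On it we use the corresponding integrals over $(-\infty,0)$, with the weight $e^{\mu_3s}$ for the
third equation. These nonlinear corrections are cut off outside the zones.
\qed

Let $\mathcal I(\hat\zeta)=\beta I+O(1)$ be a primitive of $\beta\hat\mu/\hat a$, with $h\mathcal I$ smooth in $(\hat\zeta,h,\nu)$. The
truncated equations conserve
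\[
 L:=\ln\xi-\mathcal I(\hat\zeta).
\]
Consider a passage from $|\xi|=\rho$ in an entry zone to $\zeta=\zeta_1$, or from there to $|\xi|=\rho$ in the exit zone.
It lasts for a time $O(\beta)$, and by Lemma \ref{action} $Z$ is exponentially small outside the zones. In the
variables $(\hat\zeta,\ln\xi,\xi_3/|\xi|)$, the last one is contracted at the rate $\mu_3-\re\mu$, and solutions of the
variational equations grow at most polynomially. Hence $L$ is conserved up to an error which is
$O(h^{N-C})$ in $C^3$ with respect to the data and $\beta$, with $C$ independent of $N$. After the entry zone,
$\xi_3/|\xi|$ is equally small. We fix a large $N$ and call such errors {\em negligible}.

On the sections $|\xi|=\rho$ we use the phase $\arg\xi$ and the {\em level} $\psi:=h\re L=-\re I+O(h)$ as
coordinates. Let $z_-(\psi)<\frac1{60}<z_+(\psi)$ be the solutions of $-\re I=\psi$, and
\[
 P(\psi):=\im I(z_-(\psi))-\im I(z_+(\psi))=\int_{z_-(\psi)}^{z_+(\psi)}|\im\mu|\,d\zeta,
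 \qquad\mbox{so that }P'<0 .
\]
The map of Lemma \ref{conv}, written in levels, is denoted by $\G:(\theta,\psi)\mapsto(\phi,\psi')$. By Corollary
\ref{range}, any two levels close to $0$ are joined by a connecting orbit.

\begin{lem}\label{return}
There is a third coordinate $\sigma$ on the exit section for which the following holds, whenever
$|\sigma|\le e^{-30\beta}$.

i) Near a connecting orbit from a level close to $0$ to a small positive level, the orbit through
$(\theta,\psi,\sigma)$ returns to the exit section at
\[
 \big(\phi+\beta P_\beta(\psi'),\ \psi',\ \sigma'\big),\qquad\mbox{where }
 (\phi,\psi')=\G_\beta(\theta,\psi,\sigma)\mbox{ and }|\sigma'|\le e^{-31\beta}.
\]
Here $\G_\beta|_{\sigma=0}\to\G$ and $P_\beta\to P$ in $C^3$, with $\beta$ included among the variables, and
$|\partial_\sigma\G_\beta|\le\beta^C$.

ii) Near a connecting orbit from a level close to $0$ to the level $0$, there is a map $\G_\beta$ with the same
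convergence properties such that the orbit satisfies (\ref{far}) if
$\G_\beta(\theta,\psi,\sigma)=(\phi_0,\psi_0^*)(\beta)$. Here
\[
 \psi_0^*=o(1),\quad\partial_\beta\phi_0=b_2+o(1),\quad\partial_\beta^2\phi_0=o(1),\quad
 \partial_\beta\psi_0^*,\ \partial_\beta^2\psi_0^*=O(h).
\]

iii) For $a\in\mathcal A$, $U_a$ reaches the exit section at a point $(\theta_0,\psi_0,\sigma_0)$ with $|\sigma_0|\le e^{-31\beta}$. The
pair $(\theta_0,\psi_0)$ obeys the estimates in ii) with $b_1$ in place of $b_2$, and its dependence on $a$ is
exponentially small. For each $\beta_1$ there is $a_1\in\mathcal A$ such that
\begin{equation}\label{da}
 |\partial_a\theta_0|\ge e^{-18\beta},\qquad|\partial_a\psi_0|\le Ch|\partial_a\theta_0|
 \qquad\mbox{if }|a-a_1|\le h^2\mbox{ and }|\beta-\beta_1|\le c .
\end{equation}
\end{lem}
\proof
Let $L_\star$ be the value of $L$ for the orbit $w^+$, measured from $X^-$ between $\zeta_0$ and $\zeta_1$. By Lemma
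\ref{split}, $L_\star=O(\ln\beta)$, and its derivatives are $o(1)$. When the reference solution is changed at $\zeta_1$,
the values $L^-$ and $L^+$ before and after satisfy
\begin{equation}\label{switch}
 e^{L^+}=e^{L^-}-e^{L_\star},
\end{equation}
with negligible relative errors in each term.

The orbits with $\xi_3=0$ at $\zeta_1$ form a surface in the exit section. It converges in $C^3$ to the trace of $\W$.
Let $\sigma$ be the difference in $\xi_3$ from this surface. By (\ref{roots}) and $d\zeta\ge3|d\varrho|/\varrho$, the
integral of $(\mu_3-\re\mu)\,d\zeta$ between the exit zone and $\zeta_1$ exceeds $\frac92(10-3)>31$. So all orbits
under consideration exit with $|\sigma|\le e^{-31\beta}$.

The excursion from the exit section to the entry section takes bounded time, so it converges in
$C^3$ to $\G$. It ends with bounded $\xi_3/|\xi|$, since the orbits in $\W$ are oscillatory. If the new level is
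positive, the last term in (\ref{switch}) is exponentially smaller than the others. Then $L$ is conserved
up to the next exit. Its real part gives the level, and its imaginary part gives the phase shift
$\beta P_\beta$. Absorbing the negligible errors in $\G_\beta$, we obtain i).

By Lemma \ref{slow}, (\ref{far}) holds on a curve $\xi=O(\xi_3)$ at $\zeta_1$, in the coordinates centered at $X^+$.
Hence it holds if $L^-=L_\star$ modulo $2\pi i$, up to a negligible correction which we again absorb in
$\G_\beta$. This prescribes the level $\psi_0^*=h\re L_\star$ and the phase
$\phi_0=\im L_\star+\im\mathcal I$ at the entry point of this level. Since $\partial_\beta(\beta B_2)=b_2$, ii) follows.

For $U_a$ we have $\re L^-=-\beta\re I(z(a))+O(1)\in(-17.6\beta,-c\beta)$. So $L^+$ is exponentially close to
$L_\star+i\pi$, which gives the first part of iii) as before. Moreover,
\[
 \partial_aL^+=e^{L^--L_\star}\,\beta\,\big(\mu\,\partial_a\zeta(z(a))+o(1)\big).
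\]
The argument of this number turns at a rate of order $\beta$ in $a$, and at a bounded rate in $\beta$. We choose
$a_1$ in the middle half of $\mathcal A$ such that it is purely imaginary at $\beta_1$. This yields (\ref{da}).
\qed

\section{Matching two Cantor sets. Proof of Theorem \ref{theo1}}
Let $\Gamma(\theta,\psi)$ be the level component of $\G$, and $\Gamma^*(\phi,\psi')$ that of a local inverse of $\G$. Put
\[
 \omega:=\partial_\theta P(\Gamma),\qquad\omega^*:=-\partial_\phi P(\Gamma^*),\qquad
 \kappa:=\partial_\theta\ln|\omega|,\qquad\kappa^*:=\partial_\phi\ln|\omega^*| .
\]
We first select finitely many connecting orbits, called {\em nodes}, near which all excursions will take place.

\begin{lem}\label{nodes}
There are a small $\nu_\star>0$ with $b_2/b_1\notin\mathbb Q$, small levels $l_0=0<l_1,\dots,l_5$, and the following
nodes, all with $\partial_\theta\Gamma\ne0$.\\
i) Forward nodes from $l_i$ to $l_j$ for $i\in\{0,1,2,3\}$ and $j\in\{1,2,3\}\setminus\{i\}$. For each $i$, their values of
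$\kappa$ are nonzero and distinct.\\
ii) Backward nodes from $l_4$ to $l_0$, from $l_5$ to $l_4$ and from $l_4$ to $l_5$. At these, $\G$ is locally invertible, and
$\kappa^*$ is either nonzero or vanishes identically nearby.\\
iii) Middle nodes from each of $l_1,l_2,l_3$ to each of $l_4,l_5$.
\end{lem}
\proof
Corollary \ref{range} provides the connections. Fix $z_-$. On each component of $\{\theta:z_+<z_M\}$, $z_+$ is
not constant and has a minimum, at which $\omega=0$. So $\kappa$ is not constant there. By analyticity, each
condition in i) and iii) thus excludes only countably many arrival levels once the other levels are
given.

By Lemma \ref{conv}, the conditions in ii) fail only on a null set of $(\theta,z_-)$, and hence of $(z_-,z_+)$.
Since $z_b'(0)\ne0$, almost every $(\nu_\star,l_1,\dots,l_5)$ avoids these exceptions. By Lemma \ref{action},
almost every $\nu_\star$ also makes $b_2/b_1$ irrational.
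\qed

For the moment we put $\sigma=0$ in all maps. Starting from the points in Lemma \ref{return}, define
\begin{align*}
 (\phi,\psi_{j+1})&=\G_\beta(\theta_j,\psi_j), & \theta_{j+1}&=\phi+\beta P_\beta(\psi_{j+1}),\\
 (\theta,\psi^*_{j+1})&=\G_\beta^{-1}(\phi_j,\psi^*_j), & \phi_{j+1}&=\theta-\beta P_\beta(\psi^*_{j+1}),
\end{align*}
as long as the points are close to forward nodes and to images of backward nodes, respectively. Let
$\alpha_j:=\partial_\beta\theta_j$ and $\alpha_j^*:=\partial_\beta\phi_j$. The chain rule gives by induction, uniformly in $j$,
\begin{equation}\label{expand}
 |\partial_\beta\psi_j|\le Ch|\alpha_j|,\qquad
 \alpha_{j+1}=\beta\big(\omega(\theta_j,\psi_j)+o(1)\big)\alpha_j,\qquad
 |\partial_\beta^2\theta_j|+|\partial_\beta^2\psi_j|=o(\alpha_j^2).
\end{equation}
For the last estimate, note that the second derivatives at step $j+1$ are
$O(\beta\alpha_j^2)=O(h\alpha_{j+1}^2)$. The same relations hold backward with $\omega^*$. By (\ref{da}), the first two
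also hold for derivatives with respect to $a$.

The key step is to keep both sequences near the nodes by means of the single parameter $\beta$.

\begin{lem}\label{cantor}
Let $\eta>0$ be small. For all $n$ sufficiently close to $2$, there exist $(a,\beta)$ in the middle half of a
rectangle on which (\ref{da}) holds, and $i,j\ge1$, with the following properties. All points up to
$(\theta_i,\psi_i)$ and $(\phi_j,\psi_j^*)$ are within $C\eta$ of their nodes, and
\[
 e^{20\beta}\le|\alpha_i|,|\alpha_j^*|\le e^{21\beta},\qquad
 c\beta^{-2/3}\le|\alpha_i/\alpha_j^*|\le C\beta^{2/3}.
\]
\end{lem}
\proof
Suppose that $\psi_i$ is close to one of $l_0,\dots,l_3$. We say that $\theta_i$ is {\em aimed} at a node starting from that
level if it is near the phase of the node and $\Gamma(\theta_i,\psi_i)$ is within $\eta$ of its arrival level. This confines
$\theta_i$ to an arc of length at least $c\eta$. We use the same word for $\phi_j$.

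Inductively we construct $\beta$, $i$ and $j$ such that $\theta_i$ and $\phi_j$ are aimed, the ratio $\alpha_i/\alpha_j^*$ obeys the stated
bounds, and one of the following holds:
\begin{itemize}
\item[(a)] one of $|\alpha_i|$, $|\alpha_j^*|$ exceeds the other by a factor $c\beta^{1/3}$;
\item[(b)] $|\alpha_i\kappa-\alpha_j^*\kappa^*|\ge c\min\{|\alpha_i|,|\alpha_j^*|\}$ for all values of $\kappa$ and $\kappa^*$ within distance
$C\eta$ of the two current nodes.
\end{itemize}
If the ratio is known up to a factor $1+O(\eta)$, then by Lemma \ref{nodes} at least one of the available
forward nodes satisfies (b). To start with $i=j=0$, we choose such a node. Since $b_2/b_1$ is irrational, a
bounded change of $\beta$ aims both $\theta_0$ and $\phi_0$. We then fix $a=a_1$ as in Lemma \ref{return} iii).

{\em If one slope exceeds the other by more than $\beta^{2/3}$,} we advance only the sequence with the smaller
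slope. Its next phase makes a full turn while the other current phase moves by $O(\beta^{-1/3})$. So we can
aim it, and (a) holds afterwards.

{\em Otherwise we advance both sequences.} By (\ref{expand}), the new ratio is known up to a factor
$1+O(\eta)$, and we choose the next forward node according to (b). We claim that $\theta_{i+1}$ and $\phi_{j+1}$ can be
aimed simultaneously after changing $\beta$ by $t/\max\{|\alpha_i|,|\alpha_j^*|\}$ with $|t|\le\eta$. If not, take a sequence of
counterexamples with $\beta\to\infty$ along which $\alpha_i/\alpha_j^*$ converges in $[-\infty,\infty]$. As functions of $t$, both new
phases have slopes of modulus at least $c\beta^{1/3}$, while the arcs to be hit move at bounded speed.

If the limit is $0$ or infinite, the faster phase makes many turns while the slower one crosses its arc.
If it is finite and nonzero, then (b) holds. By (\ref{expand}), $\theta_i$ and $\phi_j$ converge along a subsequence to
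affine functions of $t$, and $\alpha_{i+1}/\alpha_{j+1}^*$ converges to a multiple of $\omega/\omega^*$. By (b), the logarithmic
derivative of this function of $t$ does not vanish. It is therefore irrational at some $t_0\in(-\eta,\eta)$. On
intervals around $t_0$ of length $K/\beta$, with $K$ arbitrarily large, $(\theta_{i+1},\phi_{j+1})$ then converges to a piece of a
dense line in the torus. In both cases the two arcs are hit simultaneously, which proves the claim.

In such a step the current phases move by at most $2\eta$. So the new levels are within $C\eta$ of the
prescribed ones, with $C$ independent of the step. By (\ref{expand}), all later steps together move these
points by $O(h)$. The total change of $\beta$ after the start is $O(\eta)$. Each step multiplies the smaller slope by
at least $c\beta^{2/3}$, and no slope by more than $C\beta$. We stop when both exceed $e^{20\beta}$.
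\qed

At this depth the parameter $a$ has become effective.

\medskip\noindent
{\sc Proof} of Theorem \ref{theo1}.\quad
Take $(a,\beta)$, $i$ and $j$ from Lemma \ref{cantor}. By (\ref{expand}), $i,j=O(\beta/\ln\beta)$, so that factors
$C^i$ and $C^j$ are $e^{o(\beta)}$. With (\ref{da}) we obtain $|\partial_a\theta_i|\ge e^\beta$.

Changing $\beta$ moves $\phi_j$ monotonically through two full turns, while $\theta_i$ moves by $O(\beta^{2/3})$. Changing $a$
leaves $\phi_j$ unchanged and moves $\theta_i$ monotonically through a range of order $\beta^{3/4}$ in both directions.
During these changes all earlier phases and all levels, including $\psi_i$ and $\psi_j^*$, move by $o(1)$. We may
therefore use $(\theta_i,\phi_j)$, as computed with $\sigma=0$, as continuous coordinates in place of $(a,\beta)$. We restrict
them to a small rectangle around the departure and arrival phases of the appropriate middle node.

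Now we allow values $\sigma^0,\dots,\sigma^{i+j}\in[-e^{-30\beta},e^{-30\beta}]$ at the successive exits, and use them in
$\G_\beta$ and $\G_\beta^{-1}$. This changes all points by at most $e^{-30\beta}e^{22\beta}$. The pieces form a single orbit of
(\ref{sys}) if
\begin{equation}\label{match}
 \G_\beta(\theta_i,\psi_i,\sigma^i)=(\phi_j,\psi_j^*),
\end{equation}
and if each $\sigma^l$ equals the value produced by the preceding piece.

By Lemma \ref{return}, the latter values are at most $e^{-31\beta}$ in modulus. Since $\partial_\theta\Gamma\ne0$ and $\eta$ is small, the
difference of the levels in (\ref{match}) has opposite signs on the two sides $\theta_i=\mbox{const}$ of the rectangle.
If the rectangle is narrow enough in $\theta_i$, the difference of the phases has opposite signs on the other
two sides. The Poincar\'e--Miranda theorem yields a solution of all these equations.

By Lemma \ref{return} ii) and iii), the corresponding $U_a$ is global and positive and satisfies (\ref{far}). Its
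even extension solves (\ref{prof}). Since $4-n\gamma=nh/2$ is small, and since the argument applies to all $n>2$
sufficiently close to $2$, the theorem is proved.
\qed

\section{Localization. Proof of Theorem \ref{theo2}}
By scaling it suffices to construct an even solution on $\R/8\mathbb Z$, for this solves (\ref{0}) in $(-4,4)$. We use
two standard facts. Smooth positive data give a unique smooth solution, which depends continuously on
the data and extends as long as it stays positive and bounded in $C^5$ (\cite{A}). Linear uniformly parabolic
equations of fourth order with H\"older continuous coefficients obey Schauder estimates, in the interior
and up to the initial time (\cite{S}).

Let $\tau:=T-t$ and $\rho:=(x^2+\tau^{2b})^{1/2}$ for $|x|\le4$, where $T$ will be small. From now on the factor $b^{1/n}$
in (\ref{ss}) is included in $U$. By (\ref{far}),
\[
 u_\star\ge c\rho^\gamma,\qquad|\partial_x^ju_\star|\le C_j\rho^{\gamma-j},\qquad n\gamma=4-\tfrac1b .
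\]
By the equation, $u_\star$ is smooth up to $t=T$ for $x\ne0$. Take an even cut-off $\chi_2$ which equals $1$ for $|x|\le2$ and
vanishes for $|x|\ge3$. The function $\chi_2u_\star+1-\chi_2$ solves the equation up to a smooth residual
$R(x,t)$ supported in $2\le|x|\le3$. Thus
\[
 \bar u:=\chi_2u_\star+1-\chi_2+\tau R(x,T)
\]
has a smooth residual with the same support which vanishes at $t=T$. We write $u=\bar u+v$.

With an even cut-off $\chi_1$ which equals $1$ for $|x|\le1$ and vanishes for $|x|\ge2$, put
\[
 V(y,\sigma):=\tau^{-(\gamma+3)b}(\chi_1v)(\tau^by,t),\qquad\sigma:=-\ln\tau .
\]
Let $H$ be the space of even functions in $L^2(\R;\langle y\rangle^{-2\gamma-7}dy)$, where $\langle y\rangle:=\sqrt{1+y^2}$. Then
$\|V\|_H^2=\int(\chi_1v)^2\rho^{-2\gamma-7}dx$, and $V_\sigma=\mathcal LV+\mathcal F$, where
\[
 \mathcal LV:=-(U^nV'''+nU^{n-1}U'''V)'-byV'+(\gamma+3)bV
\]
and $\mathcal F$ contains the nonlinear terms and the commutators with $\chi_1$.

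\begin{lem}\label{dich}
$\mathcal L$ generates a strongly continuous semigroup on $H$. There is a commuting projection $Q$ of finite
rank such that $\|e^{\sigma\mathcal L}(1-Q)\|\le Ce^{\sigma/2}$, while all eigenvalues of $\mathcal L$ on $QH$ have real part larger
than $\frac14$.
\end{lem}
\proof
The last two terms of $\mathcal L$ contribute $b(\gamma+\frac72)\|\langle y\rangle^{-1}V\|_H^2$ to $\langle\mathcal LV,V\rangle_H$. Integration by parts
and weighted interpolation therefore give
\[
 \langle\mathcal LV,V\rangle_H\le-c\|\langle y\rangle^{n\gamma/2}V''\|_H^2+C\|\langle y\rangle^{-1/(2b)}V\|_H^2 .
\]
This yields solutions by exhaustion with bounded intervals, and uniqueness by testing with cut-offs.
For large $K$, the semigroup generated by $\mathcal L-K1_{\{|y|<K\}}$ has norm at most $e^{\sigma/4}$. By Duhamel's
formula and the Aubin--Lions lemma, it differs from $e^{\sigma\mathcal L}$ by a compact operator. So the essential
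growth bound is at most $\frac14$. To the right of any larger number, the spectrum consists of finitely many
eigenvalues of finite multiplicity, and they can be split off with the stated estimate
(\cite[Theorem V.3.1]{EN}).
\qed

Choose even $\varphi_l\in C_0^\infty(\R)$ such that the $Q\varphi_l$ form a basis of $QH$. Fix a Euclidean norm $|\cdot|$ on $QH$ for
which $\mathcal L$ has numerical range in $\{\re\ge\frac14\}$. We consider initial data such that $v(\cdot,0)$ is supported near $0$,
$V$ lies in the span of the $\varphi_l$, and $|QV|\le\sqrt T$. They satisfy $|\partial_x^jv(\cdot,0)|\le C_j\sqrt T\rho^{\gamma+3-j}$.

\begin{lem}\label{boot}
Let $\eta>0$ be small, and then $T$ be small. As long as $|QV|\le\sqrt T$, the solution exists and satisfies
$|v|\le\eta\rho^{\gamma+2}$, $|v_t|\le C\rho^{\gamma+2-1/b}$ and $\|\mathcal F\|_H\le C\tau$.
\end{lem}
\proof
Assume that $|v|\le\eta\rho^{\gamma+2}$ and $|\partial_x^jv|\le\rho^{\gamma+2-j}$ for $1\le j\le5$ up to some time. Then $u$ is comparable
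to $\rho^\gamma$. View the equation for $v$ as a linear one with principal part $u^nv_{xxxx}$. On backward cylinders of width
$c\rho$ and duration $c\rho^{1/b}$, it rescales to a uniformly parabolic equation with uniformly H\"older continuous
coefficients. The same holds after one differentiation in $x$. Schauder estimates give, for small $T$,
\begin{equation}\label{sch}
 |\partial_x^jv|\le C\eta\rho^{\gamma+2-j}\quad(j\le5),\qquad|v_t|\le C\eta\rho^{\gamma+2-1/b}.
\end{equation}
This improves the assumed bounds on the derivatives.

The nonlinear terms in the equation for $v$ are $O(\rho^{\gamma+4-1/b})$, and the commutators are bounded and
supported in $1\le|x|\le2$. As $b>1$, we get $\|\mathcal F\|_H\le C\tau$. Lemma \ref{dich} then implies $\|V\|_H^2\le CT/\tau$.

Let $\vartheta>0$ be small. Where $\tau\ge\vartheta\rho^{1/b}$, the mean of $v^2$ over an interval of length $c\rho$ is thus at most
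$C_\vartheta T\rho^{2\gamma+4}$. Interpolation with (\ref{sch}) gives $|v|\le C_\vartheta T^{1/3}\rho^{\gamma+2}$ there. At any other point we
integrate $v_t$ from the last time at which $\tau=\vartheta\rho^{1/b}$, or from $t=0$. This adds at most $C\vartheta\eta\rho^{\gamma+2}$.
Choosing first $\vartheta$ and then $T$ small, we obtain $|v|\le\frac\eta2\rho^{\gamma+2}$, and the lemma follows by continuity.
\qed

It remains to eliminate the finitely many unstable directions. We do this by the topological argument
familiar from blow-up constructions (\cite{MZ}).

\medskip\noindent
{\sc Proof} of Theorem \ref{theo2}.\quad
When $|QV|=\sqrt T$, Lemma \ref{boot} gives $\frac d{d\sigma}|QV|\ge\frac14\sqrt T-CT>0$. If all our solutions left the ball
$|QV|\le\sqrt T$ before $t=T$, the exit point would define a continuous retraction of this ball onto its
boundary. By Brouwer's theorem, one solution therefore stays in it for all $t<T$.

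This solution is smooth and positive and satisfies $|u-\bar u|\le\eta\rho^{\gamma+2}$. Since $v_t$ is bounded, $u(\cdot,t)$
converges uniformly as $t\nearrow T$. The limit is comparable to $|x|^\gamma$, and by (\ref{far}) it is asymptotic to a
positive multiple of $|x|^\gamma$ as $x\to0$. Finally, $\tau^{-\gamma b}u(0,t)\to U(0)>0$.
\qed

\begin{thebibliography}{99}\small
\bibitem{A} H.~Amann: Nonhomogeneous linear and quasilinear elliptic and parabolic boundary value
problems. In: Function Spaces, Differential Operators and Nonlinear Analysis, Teubner, 1993, 9--126.
\bibitem{BBD} E.~Beretta, M.~Bertsch, R.~Dal Passo: Nonnegative solutions of a fourth-order nonlinear
degenerate parabolic equation. Arch. Rational Mech. Anal. 129 (1995), 175--200.
\bibitem{BF} F.~Bernis, A.~Friedman: Higher order nonlinear degenerate parabolic equations.
J. Differential Equations 83 (1990), 179--206.
\bibitem{BBDK} A.L.~Bertozzi, M.P.~Brenner, T.F.~Dupont, L.P.~Kadanoff: Singularities and similarities in
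interface flows. In: Trends and Perspectives in Applied Mathematics, Springer, 1994, 155--208.
\bibitem{BP} A.L.~Bertozzi, M.~Pugh: The lubrication approximation for thin viscous films: regularity and
long-time behavior of weak solutions. Comm. Pure Appl. Math. 49 (1996), 85--123.
\bibitem{BD} C.~Bonatti, L.J.~D\'iaz: Persistent nonhyperbolic transitive diffeomorphisms.
Ann. of Math. 143 (1996), 357--396.
\bibitem{CENV} P.~Constantin, T.~Elgindi, H.~Nguyen, V.~Vicol: On singularity formation in a Hele-Shaw
model. Comm. Math. Phys. 363 (2018), 139--171.
\bibitem{EN} K.-J.~Engel, R.~Nagel: One-Parameter Semigroups for Linear Evolution Equations. Springer, 2000.
\bibitem{FLA} B.~Fiedler, S.~Liebscher, J.C.~Alexander: Generic Hopf bifurcation from lines of equilibria
without parameters I. J. Differential Equations 167 (2000), 16--35.
\bibitem{HJrup} B.~Hilder, J.~Jansen: Finite-time rupture for the thin-film equation for $0<n<1$.
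arXiv:2612.11577.
\bibitem{HJpos} B.~Hilder, J.~Jansen: Positivity of solutions to the thin-film equation for
$n\ge\frac{87}{38}$. arXiv:2612.22845.
\bibitem{KB} J.R.~King, M.~Bowen: Touchdown-singularity formation and criticality in the thin-film
equation. Philos. Trans. Roy. Soc. A (2025).
\bibitem{MS} J.~Mallet-Paret, H.L.~Smith: The Poincar\'e--Bendixson theorem for monotone cyclic feedback
systems. J. Dynam. Differential Equations 2 (1990), 367--421.
\bibitem{MZ} F.~Merle, H.~Zaag: Stability of the blow-up profile for equations of the type
$u_t=\Delta u+|u|^{p-1}u$. Duke Math. J. 86 (1997), 143--195.
\bibitem{MY} C.G.~Moreira, J.-C.~Yoccoz: Stable intersections of regular Cantor sets with large Hausdorff
dimensions. Ann. of Math. 154 (2001), 45--96.
\bibitem{N1} A.I.~Neishtadt: Persistence of stability loss for dynamical bifurcations I, II.
Differential Equations 23 (1987), 1385--1391; 24 (1988), 171--176.
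\bibitem{N2} A.~Neishtadt: On maximal delay of stability loss for dynamical bifurcations. arXiv:2606.07662.
\bibitem{New} S.E.~Newhouse: The abundance of wild hyperbolic sets and non-smooth stable sets for
diffeomorphisms. Publ. Math. IH\'ES 50 (1979), 101--151.
\bibitem{ODB} A.~Oron, S.H.~Davis, S.G.~Bankoff: Long-scale evolution of thin liquid films.
Rev. Mod. Phys. 69 (1997), 931--980.
\bibitem{S} V.A.~Solonnikov: On boundary value problems for linear parabolic systems of differential
equations of general form. Trudy Mat. Inst. Steklov 83 (1965), 3--163.
\bibitem{W} W.~Wasow: Linear Turning Point Theory. Springer, 1985.
\end{thebibliography}
\end{document}
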